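# Absolute Continuity of Invariant Measures for Semi-Linear SPDEs: Three-Dimensional Navier–Stokes Equations and a Sharp Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** By coupling with a paradifferential equation that preserves a Gaussian measure, we prove that every stationary Leray solution of the stochastic Navier–Stokes equations on $\mathbb T^3$ has a law equivalent to the Gaussian invariant measure of the Stokes equation. This holds for every viscosity and every power-law noise with finite energy input. More generally, for the dissipation $(-\Delta)^\alpha$ on $\mathbb T^d$ and sufficiently regular power-law noise, the law of the solution at a fixed time is equivalent to the Gaussian measure if $\alpha>d/4$ and singular to it if $\alpha\le d/4$. For general measurable drifts, we extend the known integrability condition for the existence of an absolutely continuous invariant measure to the optimal scale.

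## 1 Introduction

Since the works of Shigekawa [Sh] and Bogachev–Röckner [BR], invariant probability measures of semi-linear SPDEs have been studied through their densities with respect to the Gaussian invariant measure of the linear part. See [BKRS, W17] and references therein, and [DFPR, ABGS] for the well-posedness of such equations with irregular drifts. When the nonlinearity loses derivatives, the existence of the density is itself a problem, see [MS, MRS, CHT].

The present paper solves this problem for Navier–Stokes equations with regular power-law noise, in every dimension and for every order of dissipation. The main new tool is a coupling whose control acts on each frequency only shortly before the final time, and which is estimated in a time-dependent norm (Lemma 3.3). It is local in time, so the possibility of blow-up is no obstacle. Below the threshold, we show that a low Fourier mode of the solution can be read off from its high-frequency tail, which is impossible under the Gaussian measure. We first recall the existing results and then give an example.

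Let $A$ be a positive self-adjoint operator on a Hilbert space, with $A^{-1}$ of trace class and smallest eigenvalue $\lambda_1$. Let $\mu_0=N(0,A^{-1})$, and consider
$$dX_t=\{Z(X_t)-AX_t\}dt+\sqrt2\,dW_t.\tag{1.1}$$
By [BR], an invariant probability measure $\mu$ of the generator with $\mu(|Z|^2)<\infty$ is absolutely continuous with respect to $\mu_0$. Wang [W17, Theorem 2.5] proved that such a measure exists under the explicit condition
$$\mu_0(e^{\lambda|Z|^2})<\infty\quad\text{for some }\lambda>\tfrac1{2\lambda_1}.\tag{1.2}$$
Under further assumptions it is unique and equivalent to $\mu_0$ [W17, Theorem 2.7]. Theorem 2.4 below shows that $|Z|$ can be replaced by $|A^{-1/2}Z|$ in the first two results, and that this is the weakest possible norm.

Fluid equations lie beyond every condition of this kind. On the torus $\mathbb T^d$, $d\ge2$, let $\Lambda=(-\Delta)^{1/2}$ and $A=\Lambda^{2\alpha}$. Let $\Pi$ be the Leray projection and $B(u,v)=\Pi(u\cdot\nabla v)$. Consider
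$$du_t=\{-Au_t-B(u_t,u_t)\}dt+\sqrt2\,\Lambda^{\alpha-s}dW_t.\tag{1.3}$$
The linear part has the invariant measure $\mu_0=N(0,\Lambda^{-2s})$, and $X=\Lambda^{s-\alpha}u$ solves an equation of the form (1.1). Under $\mu_0$, the field $u$ has just under $s-\frac d2$ derivatives, and $B(u,u)$ has one fewer. So $|Z|<\infty$ calls for $\alpha>\frac d2+1$, and $|A^{-1/2}Z|<\infty$ calls for $\alpha>\frac d4+\frac12$. Both exclude $\alpha=1$.

Mattingly and Suidan [MS] proved equivalence to $\mu_0$ for hyperviscous equations in dimension two by a time-shifted Girsanov argument, developed further in [MRS]. The closest work to ours is that of Coe, Hairer and Tolomeo [CHT], who proved equivalence for $d=2$ and $\alpha=1$, and for a range of exponents $\alpha<1$. We take from them the idea of comparing (1.3) with a *nonlinear* equation which preserves $\mu_0$.

In dimension three, Markov solutions with invariant measures were constructed in [DD, FR]. Romito [R08] showed that the invariant measures of Markov selections are mutually equivalent, and Debussche and Romito [DR] obtained densities for finite-dimensional projections. To our knowledge, equivalence to a Gaussian measure was not known in dimension three, and the threshold in $\alpha$ was not known in any dimension.

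Section 2 states the results, and Sections 3–5 prove them. Section 6 contains the paraproduct estimates used in Section 3.

**Example 1.1.** For $\nu,\varepsilon>0$, consider on $\mathbb T^d$
$$du_t=\{\nu\Delta u_t-B(u_t,u_t)\}dt+\varepsilon\Lambda^{-\sigma}dW_t,\qquad \mu_0=N\Big(0,\frac{\varepsilon^2}{2\nu}\Lambda^{-2\sigma-2}\Big).$$
Rescaling time and $u$ gives (1.3) with $\alpha=1$, $s=\sigma+1$, and $B$ multiplied by a positive constant. This constant does not affect any proof below.

(1) Let $d=3$ and $\sigma>\frac32$, which is exactly the condition for finite energy input. By Corollary 2.2, the law of every stationary Leray solution is equivalent to $\mu_0$.

(2) Let $d\ge4$ and $\sigma>d$. By Theorem 2.3, the law of the local strong solution is singular to $\mu_0$ at every positive time.

## 2 Main results

In the first two subsections, $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ carries the normalized Lebesgue measure, and all function spaces consist of real, mean-zero, divergence-free vector fields. The process $W$ is a cylindrical Brownian motion on the corresponding space $L^2$, whose norm and inner product are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. We put $\mu_0=N(0,\Lambda^{-2s})$ and
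$$z_t=\sqrt2\int_0^te^{-(t-r)A}\Lambda^{\alpha-s}dW_r.$$

### 2.1 Equivalence for Navier–Stokes equations

**Assumption (H1).** $\alpha>\frac d4$, $s>\frac d2+1$, and $\beta$ is fixed with $\max\{1,s-2\alpha\}<\beta<s-\frac d2$.

The first two inequalities ensure that $\beta$ exists, and that $\alpha>\frac12$. Let $\|\cdot\|_\beta$ be the norm of the Hölder–Zygmund space $\mathcal C^\beta=B^\beta_{\infty,\infty}$, and let $\mathbb X$ be the closure of the trigonometric polynomials in $\mathcal C^\beta$. Since $\beta<s-\frac d2$, the process $z$ is continuous in $\mathbb X$, and $\mu_0$ is a Gaussian measure on $\mathbb X$ with full support.

For $u_0\in\mathbb X$, equation (1.3) has a unique mild solution in $\mathbb X$ up to a life time $\zeta>0$ (Lemma 3.1). Let
$$P_t(u_0,E)=\mathbb P(u_t\in E,\ t<\zeta).$$

**Theorem 2.1.** *Assume* **(H1)**. *For every $u_0\in\mathbb X$ and $t>0$, the measure $P_t(u_0,\cdot)$ is equivalent to $\mu_0$. In particular, every invariant probability measure of $P_t$ is equivalent to $\mu_0$.*

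Now let $d=3$ and $\alpha=1$. A *Leray solution* is a process $u$, adapted to a filtration for which $W$ is a cylindrical Brownian motion, such that almost surely:

- $u$ is weakly continuous in $L^2$, belongs to $L^2_{loc}([0,\infty);H^1)$, and solves (1.3) in the sense of distributions;
- for almost every $r>0$ and all $t\ge r$, the function $y=u-z$ satisfies
$$\|y_t\|^2+2\int_r^t\|\nabla y_{r'}\|^2dr'\le\|y_r\|^2-2\int_r^t\langle u_{r'}\cdot\nabla z_{r'},y_{r'}\rangle\,dr'.\tag{2.1}$$

Leray solutions with a given initial value in $L^2$, as well as stationary ones, are obtained by the usual approximations; see [FG, F, R10].

**Corollary 2.2.** *Let $d=3$, $\alpha=1$ and $s>\frac52$. Let $u$ be any Leray solution, and let $\mu_t$ be the law of $u_t$.*

1. *We have $\mu_0\ll\mu_t$ for all $t>0$, and $\mu_t\ll\mu_0$ for almost all $t>0$. (Here $\mu_0$ is the Gaussian measure, not the initial law.)*
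2. *If $\mu_t=\mu$ for all $t>0$, then $\mu$ is equivalent to $\mu_0$. Moreover, the total variation distance between the laws of $(\hat u(k))_{|k|>N}$ under $\mu$ and under $\mu_0$ tends to $0$ as $N\to\infty$.*

**Remark 2.1.** (1) No smallness, Markov property or uniqueness is assumed. The corollary does not decide whether blow-up occurs or whether the stationary law is unique.

(2) For $d=2$, Theorem 2.1 covers all $\alpha>\frac12$. By the next theorem this range cannot be enlarged.

### 2.2 Singularity for Navier–Stokes equations

**Assumption (H2).** $0<\alpha\le\frac d4$, $s>d+1$, and $a$ is fixed with $\frac{2s+1}3-\frac d6<a<s-\frac d2$.

Such an $a$ exists and satisfies $a>\frac d2+1$. A *local solution in $H^a$* is an adapted process which is continuous in $H^a$ and solves (1.3) on $[0,\zeta)$, for some stopping time $\zeta$. Its initial value may be random.

**Theorem 2.3.** *Assume* **(H2)**. *For every local solution in $H^a$ and every $t>0$, the measure $\mathbb P(u_t\in\cdot,\ t<\zeta)$ is singular to $\mu_0$. In particular, every stationary solution which is continuous in $H^a$ has a law singular to $\mu_0$.*

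**Remark 2.2.** For $\alpha>\frac12$, local solutions in $H^a$ are provided by Lemma 3.1 with $\beta\in(a,s-\frac d2)$. For arbitrary $\alpha>0$ and $s>d+4$, one can take $a<s-\frac d2-1$. Then $z$ is continuous in $H^{a+1}$, and the classical energy method applied to $u-z$ gives local existence and uniqueness. So for $s>d+4$, Theorems 2.1 and 2.3 give a dichotomy for all $d\ge2$ and $\alpha>0$. For invariant measures when $d=2$ and $\alpha$ is small, see [CGV].

### 2.3 An integrability condition at the optimal scale

Let $(\lambda_i)_{i\ge1}$ be positive numbers, and let $\mu_0=\prod_iN(0,\lambda_i^{-1})$ on $\mathbb R^{\mathbb N}$. For Borel functions $Z_i$, put
$$L=\sum_i\{\partial_i^2+(Z_i-\lambda_ix_i)\partial_i\},\qquad |Z|_{-1}^2=\sum_i\lambda_i^{-1}Z_i^2.$$
For a probability measure $\mu$, we write $L^*\mu=0$ if $Lf\in L^1(\mu)$ and $\mu(Lf)=0$ for all $f=\phi(x_1,\dots,x_n)$ with $n\ge1$ and $\phi\in C_0^\infty(\mathbb R^n)$. Let ${\rm Ent}(\mu)$ be the relative entropy of $\mu$ with respect to $\mu_0$.

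**Theorem 2.4.**

1. *If $L^*\mu=0$, then ${\rm Ent}(\mu)\le\frac12\mu(|Z|_{-1}^2)$.*
2. *If $\mu_0(e^{\lambda|Z|_{-1}^2})<\infty$ for some $\lambda>\frac12$, then there is a probability measure $\mu\ll\mu_0$ with $L^*\mu=0$ and*
$${\rm Ent}(\mu)\le\frac{\log\mu_0(e^{\lambda|Z|_{-1}^2})}{2\lambda-1}.$$

**Remark 2.3.** The condition in (2) is weaker than (1.2), since $|Z|^2_{-1}\le|Z|^2/\lambda_1$ in that setting. For constant $Z$, the measure $\prod_iN(Z_i/\lambda_i,\lambda_i^{-1})$ gives equality in (1), and it is singular to $\mu_0$ when $|Z|_{-1}=\infty$. For $Z=(\lambda_1x_1,0,0,\dots)$, the exponential moment is finite for all $\lambda<\frac12$, but there is no invariant probability measure. So neither the norm nor the constants can be improved.

## 3 Proofs of Theorem 2.1 and Corollary 2.2

We replace $B$ by a bilinear map $\tilde B$ whose equation preserves $\mu_0$, and such that $B(u,u)-\tilde B(u,u)$ is as regular as $u$. We then show that the two equations have nearly the same transition probabilities at short times.

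Take radial functions $\varphi,\chi\in C_0^\infty(\mathbb R^d;\mathbb R)$ such that:

- $\varphi$ is supported in $\{\frac12\le|\xi|\le2\}$, and $\sum_{j\ge0}\varphi(2^{-j}\xi)^2=1$ for $|\xi|\ge1$;
- $\chi=1$ on $\{|\xi|\le\frac1{16}\}$, and $\chi=0$ on $\{|\xi|\ge\frac18\}$.

Let $\Delta_j$ and $S_j$ be the Fourier multipliers with symbols $\varphi(2^{-j}k)$ and $\chi(2^{-j}k)$. We use the norm $\|u\|_\beta=\sup_{j\ge0}2^{j\beta}\|\Delta_ju\|_\infty$. Define
$$B_j(w,v)=\Lambda^{-s}\Delta_j\Pi\big(S_jw\cdot\nabla\Delta_j\Lambda^sv\big),\qquad \tilde B=\sum_{j\ge0}B_j,\qquad \tilde B^{(n)}=\sum_{j\le n}B_j.\tag{3.1}$$
The *reference equation* is (1.3) with $\tilde B$ in place of $B$. Its transition kernel, killed at the life time, is denoted by $\tilde P_t$.

Fix $\vartheta\in(1,2\alpha)$. By (6.1) and the algebra property of $\mathcal C^{\beta-1}$, the maps $B,\tilde B,\tilde B^{(n)}$ are uniformly bounded from $\mathcal C^\beta\times\mathcal C^\beta$ to $\mathcal C^{\beta-1}$. Also by (6.1), $\tilde B^{(n)}\to\tilde B$ in the norm of bilinear maps into $\mathcal C^{\beta-\vartheta}$.

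**Lemma 3.1.** *Let $\alpha>\frac12$, $\beta>1$ and $N\in\{B,\tilde B,\tilde B^{(n)}\}$. For $u_0\in\mathbb X$ and $z\in C([0,\infty);\mathbb X)$ with $z_0=0$, the equation*
$$u_t=e^{-tA}u_0-\int_0^te^{-(t-r)A}N(u_r,u_r)\,dr+z_t\tag{3.2}$$
*has a unique maximal solution in $C([0,\zeta);\mathbb X)$, and its norm blows up at $\zeta$ if $\zeta<\infty$. Moreover:*

1. *For $R>0$ there are $R'\ge1$ and $T_R\in(0,1]$ with the following property. If $T\le T_R$, $\|u_0\|_\beta\le R+1$ and $\sup_{[0,T]}\|z\|_\beta\le1$, then $\zeta>T$ and $\sup_{[0,T]}\|u\|_\beta<R'$.*
2. *For $T<\zeta$, the solution on $[0,T]$ persists and varies continuously under small perturbations of $(u_0,z)$. If $N=\tilde B$, it is the uniform limit on $[0,T]$ of the solutions for $\tilde B^{(n)}$.*

*Proof.* The standard bound $\|e^{-tA}\Delta_jf\|_\infty\le Ce^{-ct2^{2\alpha j}}\|\Delta_jf\|_\infty$ gives
$$\|e^{-tA}f\|_\beta\le Ct^{-\vartheta/(2\alpha)}\|f\|_{\beta-\vartheta},\qquad t\le1.$$
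The singularity is integrable, and $e^{-tA}$ is strongly continuous on $\mathbb X$. So existence, uniqueness, the blow-up alternative and (1) follow from the contraction principle. Assertion (2) follows from Gronwall's lemma with this singular kernel. ∎

The solution is a non-anticipating function of $(u_0,z)$, so $P_t$ and $\tilde P_t$ are sub-Markov semigroups.

**Lemma 3.2.** *$\mu_0(\tilde P_tf)\le\mu_0(f)$ for all $t>0$ and all Borel functions $f\ge0$.*

*Proof.* The map $\tilde B^{(n)}$ involves only the finite-dimensional space $\mathbb H_n$ of modes $|k|\le2^{n+1}$. In the equation with $\tilde B^{(n)}$, the remaining modes are independent Ornstein–Uhlenbeck processes.

Since $S_jv$ is divergence-free, the map $w\mapsto B_j(v,w)$ is skew-adjoint in $H^s$ and hence has trace zero on $\mathbb H_n$. The map $w\mapsto B_j(w,v)$ has the form $\Delta_jYS_j$, so it has trace zero because $S_j\Delta_j=0$. Thus the vector field $v\mapsto\tilde B^{(n)}(v,v)$ on $\mathbb H_n$ is divergence-free and is orthogonal to $v$ in $H^s$.

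It follows that the density $Ce^{-\|v\|_{H^s}^2/2}$ is infinitesimally invariant for the SDE on $\mathbb H_n$. This SDE has smooth coefficients and does not explode, because $\|v\|_{H^s}^2$ is a Lyapunov function. So the density is invariant [E].

Therefore $\mu_0$ is invariant for the equation with $\tilde B^{(n)}$. Lemma 3.1(2) and Fatou's lemma give the assertion for $0\le f\in C_b(\mathbb X)$, and hence for all Borel $f\ge0$. ∎

The next lemma is the key step. It is a coupling by change of measure in the sense of [ATW], with a feedback of order $(T-t)^{-1}$ as in [W11], but restricted to the frequencies which the dissipation no longer has time to damp.

**Lemma 3.3.** *For every $R>0$ there is a function $\varepsilon_R$, with $\varepsilon_R(T)\to0$ as $T\downarrow0$, such that*
$$|P_T(u_0,E)-\tilde P_T(v_0,E)|\le\varepsilon_R(T)$$
*for all Borel sets $E$, whenever $\min\{\|u_0\|_\beta,\|v_0\|_\beta\}\le R$ and $\|u_0-v_0\|_\beta\le T\le1$.*

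*Proof.* Take $R'$ and $T_R$ from Lemma 3.1. We may assume $T\le T_R$.

**(a) The coupling.** For a constant $K$ to be chosen, put
$$G_t=\Big(\frac K{T-t}-A\Big)^+,\qquad t<T.$$
This operator has finite rank. Let $u$ solve (1.3) from $u_0$, and let $v$ solve
$$dv_t=\{-Av_t-\tilde B(v_t,v_t)+G_t(u_t-v_t)\}dt+\sqrt2\,\Lambda^{\alpha-s}dW_t$$
from $v_0$. The additional term is Lipschitz on compact subintervals of $[0,T)$. So, as in Lemma 3.1, $v$ exists and is adapted on $[0,\sigma)$, where
$$\sigma=T\wedge\inf\{t:\|u_t\|_\beta\vee\|v_t\|_\beta\ge R'\}.$$
With $D(u)=B(u,u)-\tilde B(u,u)$, the difference $w=u-v$ satisfies
$$\partial_tw=-\max\Big\{A,\frac K{T-t}\Big\}w-\tilde B(v,w)-\tilde B(w,u)-D(u).\tag{3.3}$$

**(b) Estimate of the difference.** Fix $b$ with $\max\{1,s-2\alpha\}<b<\beta$, and set
$$m_t(\rho)=\frac{\rho^b}{1+(T-t)\rho},\qquad Y_t=\|m_t(\Lambda)w_t\|.$$
For $\rho\ge1$ we have
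$$\frac12\le m_t(\rho)\le\min\Big\{\rho^b,\frac{\rho^{b-1}}{T-t}\Big\},\qquad \partial_tm_t\le\frac{m_t}{T-t}.$$
Moreover, $m_t$ satisfies the hypothesis of Theorem 6.1(3) uniformly in $t$ and $T$. On $[0,\sigma)$, the estimates (6.3), (6.1) and (6.2) give, respectively,
$$|\langle m_t\tilde B(v,w),m_tw\rangle|\le CR'Y_t^2,$$
$$\|m_t\tilde B(w,u)\|\le C\sum_{j\ge0}\frac{2^{j(b-1)}}{T-t}\,2^{j(1-\beta)}\|w\|\,\|u\|_\beta\le\frac{CR'}{T-t}Y_t,$$
$$\|m_tD(u)\|\le\|D(u)\|_{H^b}\le CR'^2.$$

The last three terms of (3.3) are continuous in $H^{b-1}$. So we may write the energy identity for each Fourier mode and sum over the modes. With $C_1$ independent of $K$ and $T$, this gives
$$\frac12\frac d{dt}Y_t^2\le\frac{1-K+C_1R'}{T-t}Y_t^2+C_1R'^2Y_t.$$
Choose $K=C_1R'+3$. Then $\frac d{dt}\{(T-t)^{-2}Y_t\}\le C_1R'^2(T-t)^{-2}$. Since $Y_0\le C\|w_0\|_\beta\le CT$, we obtain
$$Y_t\le C_R(T-t),\qquad t<\sigma.\tag{3.4}$$

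**(c) The cost of the control.** Let $\eta_t=2^{-1/2}\Lambda^{s-\alpha}G_tw_t1_{\{t<\sigma\}}$. It involves only modes with $|k|^{2\alpha}\le K/(T-t)$. For these modes $(T-t)|k|\le K$, because $2\alpha>1$. Hence (3.4) gives
$$\|\eta_t\|\le\frac K{T-t}\max_{|k|^{2\alpha}\le K/(T-t)}\frac{|k|^{s-\alpha}}{m_t(|k|)}\,Y_t\,1_{\{t<\sigma\}}\le C_R(T-t)^{-(s-\alpha-b)^+/(2\alpha)}.$$
Since $b>s-2\alpha$, the number $\delta=1-(s-\alpha-b)^+/\alpha$ is positive, and
$$\int_0^T\|\eta_t\|^2dt\le C_RT^\delta.\tag{3.5}$$

**(d) Change of measure.** By (3.5) and Girsanov's theorem, $\tilde W=W+\int_0^\cdot\eta_t\,dt$ is a cylindrical Brownian motion under a probability measure $\mathbb Q$ equivalent to $\mathbb P$. By Pinsker's inequality,
$$\sup_F|\mathbb P(F)-\mathbb Q(F)|\le C_RT^{\delta/2}.$$
Let $\tilde z$ be the stochastic convolution of $\tilde W$, and let $\bar v$ be the maximal solution of the reference equation driven by $\tilde W$ and starting at $v_0$. By uniqueness, $\bar v=v$ on $[0,\sigma)$.

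Let $\Omega_0$ be the event that both $\sup_{[0,T]}\|z\|_\beta\le1$ and $\sup_{[0,T]}\|\tilde z\|_\beta\le1$. On $\Omega_0$, Lemma 3.1(1) shows that $u$ and $\bar v$ exist on $[0,T]$ with norms below $R'$. So $\sigma=T$ there, and (3.4) gives $u_T=\bar v_T$. Under $\mathbb Q$, the process $\tilde z$ has the law of $z$, and $\bar v_T$ has the killed law $\tilde P_T(v_0,\cdot)$. Therefore
$$|P_T(u_0,E)-\tilde P_T(v_0,E)|\le2\,\mathbb P\Big(\sup_{[0,T]}\|z\|_\beta>1\Big)+2C_RT^{\delta/2}.$$
The right side tends to $0$ as $T\downarrow0$. ∎

*Proof of Theorem 2.1.* **(a) Absolute continuity.** Let $\mu_0(E)=0$. By Lemma 3.2, $\tilde P_T(v_0,E)=0$ for $\mu_0$-almost every $v_0$, and so for a dense set of $v_0$. Lemma 3.3 then gives $P_T(y,E)\le\varepsilon_R(T)$ whenever $\|y\|_\beta\le R$. By the Markov property at time $t-T$,
$$P_t(u_0,E)\le\varepsilon_R(T)+\mathbb P\Big(t<\zeta,\ \sup_{[0,t]}\|u\|_\beta>R\Big).$$
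Letting $T\downarrow0$ and then $R\to\infty$, we get $P_t(u_0,E)=0$.

**(b) Irreducibility.** Let $U\subset\mathbb X$ be open and non-empty. Take a continuous path $\bar u:[0,t]\to\mathbb X$ from $u_0$ to a point of $U$. Define $\bar z$ so that $(\bar u,\bar z)$ satisfies (3.2) with $N=B$.

The Cameron–Martin space of $z$ contains every smooth path which starts at $0$ and involves finitely many modes. Hence the law of $z$ has full support among the continuous $\mathbb X$-valued paths starting at $0$. By Lemma 3.1(2) applied near $\bar z$, we have $P_t(u_0,U)>0$.

**(c) Positivity.** Let $\mu_0(E)>0$. We may assume that $E$ lies in a ball of radius $R$ about $0$. By Lemma 3.2, $\tilde P_T$ is a contraction on $L^1(\mu_0)$. Also, $\tilde P_Tf\to f$ pointwise as $T\downarrow0$ for $f\in C_b(\mathbb X)$. So $\tilde P_T1_E\to1_E$ in $L^1(\mu_0)$.

Thus we can find $T<t\wedge1$ and $v_0\in E$ with $\varepsilon_R(T)<\frac14$ and $\tilde P_T(v_0,E)>\frac34$. By Lemma 3.3, $P_T(\cdot,E)>\frac12$ on the open ball $U$ of radius $T$ about $v_0$. Then (b) gives
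$$P_t(u_0,E)\ge\tfrac12P_{t-T}(u_0,U)>0.\qquad∎$$

*Proof of Corollary 2.2.* We use two classical facts about the equation $\partial_ty=\Delta y-B(y+z,y+z)$ on $\mathbb T^3$, for a fixed path $z$; see [F]. Since $z$ is Lipschitz in space, their proofs are the same as for $z=0$.

- For every value $y_r\in H^1$ there is a strong solution in $C([r,r'];H^1)\cap L^2([r,r'];H^2)$, for some $r'>r$.
- A weak solution which has the same value at $r$ and satisfies (2.1) from $r$ coincides with any strong solution, as long as the latter exists.

For a strong solution, $u=y+z$ is continuous in $L^6$. Repeated use of (3.2) puts it in $L^q$ for all $q<\infty$, then in $\mathcal C^{1/2}$, and finally in $\mathbb X$, continuously on $(r,r']$. Conversely, a mild solution in $\mathbb X$ is a strong solution.

Let $\mathcal R$ be the random open set of times near which $u$ is continuous in $\mathbb X$. By the above, almost every $r$ either lies in $\mathcal R$ or is the left endpoint of one of its countably many components. So $\mathcal R$ has full Lebesgue measure almost surely.

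If $t\in\mathcal R$, there is a rational $r<t$ such that $u_r\in\mathbb X$ and $u$ agrees on $[r,t]$ with the mild solution starting from $u_r$. By Fubini's theorem, for almost every $t$ this happens with probability one. For such $t$ and $\mu_0(E)=0$, Theorem 2.1 gives
$$\mathbb P(u_t\in E)\le\sum_{r\in\mathbb Q\cap(0,t)}\mathbb E\big[1_{\mathbb X}(u_r)P_{t-r}(u_r,E)\big]=0.$$

Next, let $t>0$ be arbitrary. Choose $r\in(0,t)$ such that, almost surely, $u_r\in\mathbb X$ and (2.1) holds from $r$. If $\mu_0(E)>0$, weak–strong uniqueness and Theorem 2.1 give
$$\mathbb P(u_t\in E)\ge\mathbb E\,P_{t-r}(u_r,E)>0.$$
This proves (1) and the equivalence in (2).

Finally, the conditional expectation of $d\mu/d\mu_0$ given the modes $|k|>N$ converges to $1$ in $L^1(\mu_0)$, by backward martingale convergence and Kolmogorov's zero–one law. This is the last assertion. ∎

## 4 Proof of Theorem 2.3

The strain of the flow changes the covariance of the modes of size $L$ by a relative amount $L^{-2\alpha}$. There are about $L^d$ such modes, so the change can be detected when $4\alpha\le d$. We construct a statistic which detects it. A similar strategy is used in [HKN] for singular SPDEs.

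Let $x=\Lambda^su$, and let $\Pi_\xi=I-\xi\xi^T/|\xi|^2$. The dot denotes the bilinear product on $\mathbb C^d$. For $p\in\mathbb Z^d$ and a continuous matrix-valued function $F$ with compact support in $\mathbb R^d\setminus\{0\}$, put
$$Q_L^{p,F}(f,g)=L^{-d}\sum_{k+n=p}\hat f(k)\cdot F\Big(\frac{n-k}{2L}\Big)\hat g(n).$$
We call $F$ *symmetric* if $F(-\xi)=F(\xi)^T$. In this case $Q_L^{p,F}$ is a symmetric form. Symmetrizing $F$ does not change $Q^{p,F}_L(x,x)$.

For $\varrho\in(0,1)$, let
$$\mathcal E_L^\varrho(x)=L^{-d}\sum_{\varrho L/4\le|k|\le4L/\varrho}|\hat x(k)|^2.$$
Throughout, $L$ is large, and constants may depend on $p$ and $\varrho$.

**Lemma 4.1.** *Let $F\in C^1$ be symmetric and supported in $\{\varrho\le|\xi|\le1/\varrho\}$. For $u\in H^a$,*
$$Q_L^{p,F}(\Lambda^sB(u,u),x)=iL^{-d}\sum_{0<|q|\le\varrho L/8}\ \sum_{l+n=p-q}\hat x(l)\cdot G_q^L[\hat u(q)](n)\,\hat x(n)+{\rm Rem},\tag{4.1}$$
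*with the following properties.*

1. *$|{\rm Rem}|\le CL^{-\delta}\|F\|_\infty\|u\|_{H^a}^3$, where $\delta=3a-2s-1+\frac d2>0$.*
2. *The matrices $G_q^L[h](n)$ are linear in $h\perp q$ and in $F$. They are bounded by $C|q||h|\|F\|_{C^1}$, and vanish unless $|l|,|n|\in[\varrho L/4,4L/\varrho]$.*
3. *For fixed $q$ and $h$, $G_q^L[h](n)-G_q[h](n/L)\to0$ uniformly in $n$ as $L\to\infty$, where*
$$G_q[h](\xi)=(h\cdot\xi)\Big\{s\frac{q\cdot\xi}{|\xi|^2}\Pi_\xi+q\cdot\nabla\Pi_\xi\Big\}F+\frac{h\cdot p}2F+\frac{h\cdot\xi}2\,q\cdot\nabla F+q(\Pi_\xi h)^TF.$$

*In particular, since $\sum_q|q||\hat u(q)|\le C\|u\|_{H^a}$,*
$$|Q_L^{p,F}(\Lambda^sB(u,u),x)|\le C\|F\|_{C^1}\big\{\|u\|_{H^a}\mathcal E_L^\varrho(x)+L^{-\delta}\|u\|_{H^a}^3\big\}.\tag{4.2}$$

*Proof.* Put $K(n)=F((n-p/2)/L)$, so that $K(p-n)=K(n)^T$. The left side of (4.1) equals
$$iL^{-d}\sum_{q+l+n=p}|q+l|^s\,(\hat u(q)\cdot l)\ \Pi_{q+l}\hat u(l)\cdot K(n)\hat x(n).$$
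Only terms with $|n|,|q+l|\in[\varrho L/2,2L/\varrho]$ contribute. We split the sum into three disjoint parts.

*Terms with $|q|,|l|>\varrho L/8$.* These form Rem. We have $|\hat u(q)\cdot l|=|\hat u(q)\cdot(q+l)|\le CL|\hat u(q)|$. Use the $\ell^1$ norm in $q$ and the $\ell^2$ norms in $l$ and $n$. This gives the bound
$$CL^{-d}\,L^{s+1}\,L^{d/2-a}\,L^{-a}\,L^{s-a}\,\|F\|_\infty\|u\|_{H^a}^3,$$
which is (1).

*Terms with $|q|\le\varrho L/8$.* Put $h=\hat u(q)$ and $T_{l,q}=|l+q|^s|l|^{-s}\Pi_{l+q}$. The summand is $(h\cdot l)\,\hat x(l)\cdot T_{l,q}K(n)\hat x(n)$. Write $T_{l,q}=\Pi_l+(T_{l,q}-\Pi_l)$, where the last matrix is $O(|q|/L)$.

In the part with $\Pi_l$, we use $\Pi_l\hat x(l)=\hat x(l)$ and average the sum with the one obtained by exchanging $l$ and $n$. Since $K(l)^T=K(n+q)$ and $h\cdot l=h\cdot(p-n)$, this part becomes
$$\frac12\sum_{l+n=p-q}\hat x(l)\cdot\big\{(h\cdot p)K(n)+(h\cdot n)(K(n+q)-K(n))\big\}\hat x(n).$$

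*Terms with $|l|\le\varrho L/8$.* Here we exchange the names of $q$ and $l$.

Altogether (4.1) holds with $l=p-q-n$ and
$$\begin{aligned}G_q^L[h](n)={}&(h\cdot l)(T_{l,q}-\Pi_l)K(n)+\tfrac12(h\cdot p)K(n)\\&+\tfrac12(h\cdot n)\{K(n+q)-K(n)\}+q\,(T_{l,q}h)^TK(n).\end{aligned}$$
Properties (2) and (3) follow from this formula by first-order Taylor expansion. ∎

Now fix $t>0$ and $R>0$, and let $\tau=\zeta\wedge\inf\{r<\zeta:\|u_r\|_{H^a}\ge R\}$. Constants may depend on $t$ and $R$. For smooth symmetric $F$ as in Lemma 4.1 and $\theta\ge0$, put
$$F_\theta(\xi)=F(\xi)\exp\Big[-\theta\Big(\big|\xi+\tfrac p{2L}\big|^{2\alpha}+\big|\xi-\tfrac p{2L}\big|^{2\alpha}\Big)\Big],\qquad I_L^{p,F}=1_{\{p=0\}}L^{-d}\sum_n{\rm tr}\big(F(n/L)\Pi_n\big).$$
Then $F_\theta$ is symmetric and $\|F_\theta\|_{C^1}\le Ce^{-c\theta}$.

The Fourier coefficients of the noise satisfy $d\hat W(k)\,d\hat W(n)^T=1_{\{k+n=0\}}\Pi_k\,dt$. Let $0<r_0<r\le t$, and put $\theta(r')=(r-r')L^{2\alpha}$ and $\theta_0=\theta(r_0)$. On $\{r<\tau\}$, Itô's formula gives
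$$\begin{aligned}Q_L^{p,F}(x_r,x_r)={}&Q_L^{p,F_{\theta_0}}(x_{r_0},x_{r_0})+I_L^{p,F}-I_L^{p,F_{\theta_0}}+M_L\\&-2\int_{r_0}^rQ_L^{p,F_{\theta(r')}}\big(\Lambda^sB(u_{r'},u_{r'}),x_{r'}\big)\,dr',\end{aligned}\tag{4.3}$$
where
$$M_L=2\sqrt2\int_{r_0}^r1_{\{r'<\tau\}}Q_L^{p,F_{\theta(r')}}(\Lambda^\alpha dW_{r'},x_{r'}).$$
With $\mathfrak m_L=\sup_{r'\in[r_0,r]}\mathbb E[1_{\{r'<\tau\}}\mathcal E_L^\varrho(x_{r'})]$, the Itô isometry yields
$$\mathbb E|M_L|^2\le CL^{-d}\mathfrak m_L.\tag{4.4}$$

**Lemma 4.2.** *For all $\varrho\in(0,1)$ and $\epsilon\in(0,t)$,*
$$\limsup_{L\to\infty}\sup_{r\in[\epsilon,t]}\mathbb E\big[1_{\{r<\tau\}}\mathcal E_L^\varrho(x_r)\big]<\infty.\tag{4.5}$$
*Moreover, for all $p\in\mathbb Z^d$ and all continuous $F$ with compact support in $\mathbb R^d\setminus\{0\}$,*
$$\lim_{L\to\infty}\sup_{r\in[\epsilon,t]}\mathbb E\Big[1_{\{r<\tau\}}\Big|Q_L^{p,F}(x_r,x_r)-1_{\{p=0\}}\int{\rm tr}(F(\xi)\Pi_\xi)\,d\xi\Big|\Big]=0.\tag{4.6}$$

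*Proof.* Before $\tau$ we have the crude bound $\mathcal E_L^\varrho(x)\le CL^{2s}$. Take $r_0=\epsilon/2$ and $r\in[\epsilon,t]$. For smooth symmetric $F$, (4.2)–(4.4) give
$$\mathbb E\big[1_{\{r<\tau\}}|Q_L^{p,F}(x_r,x_r)-I_L^{p,F}|\big]\le C\big\{L^{2s}e^{-c\epsilon L^{2\alpha}}+L^{-d/2}\mathfrak m_L^{1/2}+L^{-2\alpha}(1+\mathfrak m_L)\big\}.\tag{4.7}$$

Suppose that the supremum in (4.5) is $O(L^\kappa)$ for all $\varrho$ and $\epsilon$, where $\kappa\ge0$. Apply (4.7) with $p=0$ and a non-negative radial scalar function $F$ which equals $1$ on a prescribed annulus. This shows that the same bound holds with $\max\{0,\frac{\kappa-d}2,\kappa-2\alpha\}$ in place of $\kappa$. Starting from $\kappa=2s$, we reach $\kappa=0$ in finitely many steps. This proves (4.5).

Now (4.7) gives (4.6) for smooth $F$. The general case follows from (4.5) by uniform approximation. ∎

*Proof of Theorem 2.3.* Take $p=e_1$ and the scalar function $F(\xi)=\psi(|\xi|)\xi_1\xi_2$, where $0\le\psi\in C_0^\infty((1,2))$ is not identically zero. Define
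$$\Phi_L(u)=L^{2\alpha}Q_L^{p,F}(\Lambda^su,\Lambda^su),\qquad \Psi_J=\frac1J\sum_{j=1}^J\Phi_{4^j}.$$

**(a) Behaviour under $\mu_0$.** Since $p\ne0$, each $\Phi_L$ is centered. By Wick's formula, $\mu_0(|\Phi_L|^2)\le CL^{4\alpha-d}\le C$. The functions $\Phi_{4^j}$ involve disjoint shells of modes, so they are independent. Hence $\Psi_J\to0$ in $L^2(\mu_0)$.

**(b) Behaviour along the solution.** Multiply (4.3), with $r=t$ and $r_0=t/2$, by $L^{2\alpha}$. On $\{t<\tau\}$ we obtain
$$\Phi_L(u_t)=o(1)+L^{2\alpha}M_L-2\int_0^{tL^{2\alpha}/2}\mathcal N_L(\theta)\,d\theta,\tag{4.8}$$
where $o(1)$ is uniform in $\omega$, and
$$\mathcal N_L(\theta)=Q_L^{p,F_\theta}\big(\Lambda^sB(u_r,u_r),x_r\big)\Big|_{r=t-\theta L^{-2\alpha}}.$$
By (4.4) and (4.5), the variables $L^{2\alpha}M_L$ with $L=4^j$ large are bounded in $L^2(\mathbb P)$. They are orthogonal, because they are driven by disjoint sets of modes. So their Cesàro means tend to $0$.

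By (4.2) and (4.5), $\mathbb E[1_{\{t<\tau\}}|\mathcal N_L(\theta)|]\le Ce^{-c\theta}$. We now find the limit of $\mathcal N_L(\theta)$ for fixed $\theta$.

As $L\to\infty$, $F_\theta$ converges in $C^1$ to $\bar F_\theta=Fe^{-2\theta|\xi|^{2\alpha}}$. In (4.1), the terms with $|q|>q_0$ contribute at most $Cq_0^{d/2+1-a}$ in $L^1(\{t<\tau\})$, uniformly in $L$. To each of the finitely many other terms we apply Lemma 4.1(3) and then (4.6), with $p-q$ in place of $p$. This is allowed because the term is linear in $\hat u_r(q)$, which is bounded and tends to $\hat u_t(q)$.

Only $q=p$ has a non-zero limit. Letting $q_0\to\infty$, and putting $h=\hat u_t(p)$, we find
$$\mathcal N_L(\theta)\to i\int{\rm tr}\big(G_p[h](\xi)\Pi_\xi\big)\,d\xi\quad\text{in }L^1(\{t<\tau\}),$$
where $G_p$ is formed with $\bar F_\theta$.

Since $h\cdot p=0$, we have
$${\rm tr}\big((p\cdot\nabla\Pi_\xi)\Pi_\xi\big)=0,\qquad \int(h\cdot\xi)\,p\cdot\nabla\bar F_\theta\,d\xi=0,\qquad h\cdot\Pi_\xi p=-\frac{(h\cdot\xi)(p\cdot\xi)}{|\xi|^2}.$$
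Together with ${\rm tr}\,\Pi_\xi=d-1$, these show that the limit equals
$$i\{s(d-1)-1\}\int\bar F_\theta(\xi)\,\frac{(h\cdot\xi)\,\xi_1}{|\xi|^2}\,d\xi.$$
By dominated convergence in $\theta$, the last term of (4.8), including the factor $-2$, converges in $L^1(\{t<\tau\})$ to $-ic_*h_2$, where
$$c_*=\{s(d-1)-1\}\int\psi(|\xi|)\,\frac{\xi_1^2\xi_2^2}{|\xi|^{2\alpha+2}}\,d\xi>0.$$
Letting $R\to\infty$, we conclude that $\Psi_J(u_t)\to-ic_*\,e_2\cdot\hat u_t(e_1)$ in probability on $\{t<\zeta\}$.

**(c) Conclusion.** Choose a subsequence $J_m$ along which the convergences in (a) and (b) both hold almost surely. The Borel set
$$E=\Big\{u:\lim_{m\to\infty}\Psi_{J_m}(u)=-ic_*\,e_2\cdot\hat u(e_1)\Big\}$$
carries the measure $\mathbb P(u_t\in\cdot,\ t<\zeta)$. On the other hand, (a) gives $\mu_0(E)\le\mu_0(e_2\cdot\hat u(e_1)=0)=0$. ∎

## 5 Proof of Theorem 2.4

We apply the Fisher information bound of [BR] along the Ornstein–Uhlenbeck flow starting from $\mu$, and then integrate in time. This use of de Bruijn's identity follows [LNP].

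*Proof of (1).* We may assume $\mu(|Z|_{-1}^2)<\infty$. The marginal of $\mu$ on the first $n$ coordinates solves the $n$-dimensional equation in which each $Z_i$ is replaced by its conditional expectation. Also, ${\rm Ent}(\mu)$ is the supremum of the entropies of these marginals. By Jensen's inequality it suffices to work in $\mathbb R^n$, with $A={\rm diag}(\lambda_i)$ and $L=L_0+Z\cdot\nabla$.

We use the following known facts ([BR], [BKRS, Chapters 2 and 3]). If $L^*\mu=0$ on $\mathbb R^n$ and $|Z|\in L^2(\mu)$, then $\mu(|x|^2)<\infty$, the identity $\mu(Lf)=0$ holds for all $f\in C_b^2$, and $\mu=\rho\mu_0$ with
$$I(\mu):=\mu_0(|\nabla\rho|^2/\rho)\le\mu(|Z|^2).\tag{5.1}$$
In particular ${\rm Ent}(\mu)<\infty$, by the Gaussian log-Sobolev inequality.

Let $X_t$ be the Ornstein–Uhlenbeck process generated by $L_0$, with $X_0\sim\mu$. Denote its semigroup by $P_t^0$ and the law of $X_t$ by $\nu_t$. For $f\in C_0^\infty$, apply $L^*\mu=0$ to $P_t^0f$. Since $L_0P_t^0=P_t^0L_0$ and $\nabla P_t^0=e^{-tA}P_t^0\nabla$, we get
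$$\nu_t(L_0f+Z^t\cdot\nabla f)=0,\qquad Z^t(y):=\mathbb E\big[e^{-tA}Z(X_0)\,\big|\,X_t=y\big].$$
So (5.1) applies to $\nu_t$ and gives $I(\nu_t)\le\mu(|e^{-tA}Z|^2)$. By de Bruijn's identity,
$${\rm Ent}(\mu)=\int_0^\infty I(\nu_t)\,dt\le\sum_i\frac{\mu(Z_i^2)}{2\lambda_i}.\qquad∎$$

*Proof of (2).* Let $\bar Z^n$ be the $\mu_0$-conditional expectation of $(Z_1,\dots,Z_n)$ given $(x_1,\dots,x_n)$, and let $Z^n=\bar Z^n1_{\{|\bar Z^n|_{-1}\le n\}}$. Then $Z_i^n\to Z_i$ in $\mu_0$-measure for each $i$. By Jensen's inequality,
$$\log\mu_0(e^{\lambda|Z^n|_{-1}^2})\le\Gamma:=\log\mu_0(e^{\lambda|Z|_{-1}^2}).$$

Since $Z^n$ is bounded, [W17, Theorem 2.3] provides an invariant probability measure for the $n$-dimensional operator with drift perturbation $Z^n$. Regard its density $\rho_n$ as a function on $\mathbb R^{\mathbb N}$. By (1) and the entropy inequality,
$$\mu_0(\rho_n\log\rho_n)\le\frac12\mu_0(\rho_n|Z^n|_{-1}^2)\le\frac1{2\lambda}\{\mu_0(\rho_n\log\rho_n)+\Gamma\}.$$
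The left side is finite, so it is at most $\Gamma/(2\lambda-1)$.

Hence $(\rho_n)$ is uniformly integrable. A subsequence converges weakly in $L^1(\mu_0)$ to a probability density $\rho$ with the same entropy bound. The entropy inequality also gives
$$\sup_n\mu_0\big(\rho_n\{Z_i^2+(Z_i^n)^2\}\big)<\infty.$$
Therefore $\mu_0(\rho_n|Z_i^n-Z_i|)\to0$. By truncating $Z_i$, we also get $\mu_0(\rho_nZ_ig)\to\mu_0(\rho Z_ig)$ along the subsequence, for every bounded $g$. So we may pass to the limit in $\mu_0(\rho_n\{L_0f+Z^n\cdot\nabla f\})=0$, and obtain $L^*(\rho\mu_0)=0$. ∎

## 6 Paraproduct estimates

The map $\tilde B$ in (3.1) is a skew-adjoint version of Bony's paraproduct; see [BCD, Chapter 2] for the general calculus. The following estimates were used in Section 3.

**Theorem 6.1.** *Let $\beta>1$ and $s>0$.*

1. *For $q\in\{2,\infty\}$ and $j\ge0$,*
$$\|B_j(w,v)\|_{L^q}\le C2^{j(1-\beta)}\|w\|_{L^q}\|v\|_\beta.\tag{6.1}$$
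2. *For $u\in\mathcal C^\beta$,*
$$\|B(u,u)-\tilde B(u,u)\|_\beta\le C\|u\|_\beta^2.\tag{6.2}$$
3. *Let $m$ be a smooth positive function on $(0,\infty)$ with $|\rho^nm^{(n)}(\rho)|\le c_nm(\rho)$ for all $n\ge1$. Then, with $C$ depending on $m$ only through the constants $c_n$,*
$$\sum_{j\ge0}|\langle m(\Lambda)B_j(v,w),m(\Lambda)w\rangle|\le C\|\nabla v\|_\infty\|m(\Lambda)w\|^2.\tag{6.3}$$

*Proof.* Assertion (1) follows from Bernstein's inequalities, since $\Lambda^{-s}\Delta_j\Pi$ has norm at most $C2^{-js}$ on $L^q$ and $\|\nabla\Delta_j\Lambda^sv\|_\infty\le C2^{j(1+s-\beta)}\|v\|_\beta$.

For the other two assertions we need a commutator bound. Let $\Theta_j$ be the multiplier with symbol $\phi(2^{-j}k)$, where $\phi\in C_0^\infty(\mathbb R^d)$ has inverse Fourier transform $\check\phi$. Writing $\Theta_j$ as a convolution on $\mathbb R^d$ and using the mean value theorem, we get
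$$\|[\Theta_j,g\cdot\nabla]f\|_{L^q}\le C2^{-j}\,\big\||y|\check\phi\big\|_{L^1(\mathbb R^d)}\|\nabla g\|_\infty\|\nabla f\|_{L^q}.\tag{6.4}$$

(2) Since $u=\sum_j\Delta_j^2u$, we have
$$B(u,u)-\tilde B(u,u)=\sum_j\Pi\,[S_ju\cdot\nabla,\Lambda^{-s}\Delta_j]\Delta_j\Lambda^su+\sum_j\Pi\big((1-S_j)u\cdot\nabla\Delta_j^2u\big).$$
The $j$-th term of the first sum has its spectrum in an annulus of size $2^j$. By (6.4), its supremum norm is at most
$$C2^{-js}2^{-j}\|\nabla u\|_\infty\,2^{j(1+s-\beta)}\|u\|_\beta\le C2^{-j\beta}\|u\|_\beta^2.$$

Next apply $\Delta_l$ to the second sum. For $j<l-5$, we may replace $1-S_j$ by $1-S_l$, because $(S_l-S_j)u\cdot\nabla\Delta_j^2u$ only has frequencies below $2^{l-1}$. We also have $\|(1-S_j)u\|_\infty\le C2^{-j\beta}\|u\|_\beta$. So the result is bounded by
$$C\sum_{j\ge0}2^{-\beta\max\{j,l\}}2^{j(1-\beta)}\|u\|_\beta^2\le C2^{-l\beta}\|u\|_\beta^2,$$
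where we used $\beta>1$. This proves (6.2).

(3) Put $f_j=\Delta_j\Lambda^sw$ and $M(\rho)=m(\rho)^2\rho^{-2s}$. Let $M_j$ be the multiplier with symbol $M(|k|)\tilde\varphi(2^{-j}k)$, where $\tilde\varphi\in C_0^\infty(\mathbb R^d\setminus\{0\})$ is real, radial, and equal to $1$ on the support of $\varphi$. The operator $X_j=S_jv\cdot\nabla$ is skew-adjoint in $L^2$, and $M_j$ is self-adjoint. Hence
$$\langle m(\Lambda)B_j(v,w),m(\Lambda)w\rangle=\langle X_jf_j,M_jf_j\rangle=\tfrac12\langle[M_j,X_j]f_j,f_j\rangle.$$
By the assumption on $m$, the symbol of $M_j$ is $M(2^j)\phi_j(2^{-j}k)$, where $(\phi_j)$ is bounded in $C_0^\infty$. So (6.4) bounds the last expression by
$$C\|\nabla v\|_\infty M(2^j)\|f_j\|^2\le C\|\nabla v\|_\infty\|\Delta_jm(\Lambda)w\|^2.$$
Summing over $j$ proves (6.3). ∎
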